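# Non-commutative crepant resolutions of Gorenstein toric singularities exist after dilation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimer models give a non-commutative crepant resolution (NCCR) of every Gorenstein toric threefold singularity. Van den Bergh conjectured that NCCRs of Gorenstein toric singularities exist in every dimension. We prove this up to a finite abelian quotient: for every lattice polytope $P$, the singularity defined by $cP$ has an NCCR for all sufficiently divisible $c$. We also prove the conjecture itself, in every dimension, for all toric local complete intersections and all alcoved polytopes.

## 1. Introduction

We work over $\mathbb C$. An *NCCR* of a normal Gorenstein domain $R$ is an algebra $\Lambda=\operatorname{End}_R(W)$, with $W\ne0$ reflexive, that is maximal Cohen–Macaulay over $R$ and has finite global dimension [V1].

Let $N\subset\mathbb Q^n$ be a lattice, and let $M$ be the group of affine functions that take integer values on $N$. An $n$-dimensional lattice polytope $P$ defines the ring
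$$R(P,N)=\mathbb C[\chi^m : m\in M,\ m|_P\ge0].$$
Write $R_P=R(P,\mathbb Z^n)$. These are exactly the Gorenstein toric rings of dimension $n+1$ without torus factors. Dilating $P$ amounts to taking a finite abelian quotient:
$$R_{cP}\cong R(P,\tfrac1c\mathbb Z^n)=(R_P)^{\mu_c^n}.$$

For $n=2$, cancellative dimer algebras are NCCRs of the rings $R_P$. This is the source of the good properties against which Beil [Be] compares non-cancellative dimer algebras. The basic question in higher dimension is whether such algebras exist at all.

**Conjecture** (Van den Bergh [V2, Conjecture 3.7]). Every $R_P$ has an NCCR.

### Previous results

The conjecture is known in the following cases.

* $P$ is a polygon: Broomhead [Br]; see also Ishii–Ueda [IU] and Špenko–Van den Bergh [SV3].
* $P$ is a simplex: one takes a skew group algebra.
* $P$ has $n+2$ vertices: Van den Bergh [V1] when the class group is $\mathbb Z$, and Tomonaga [To] and Malter–Sheshmani [MS] in general.
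* $R_P$ comes from a quasi-symmetric representation: Špenko–Van den Bergh [SV1].
* Various further families, including certain Segre products and Hibi rings. See Hanihara–Nakajima [HN] for recent results and a survey.

Non-crepant non-commutative resolutions always exist [SV1, FMS]. For crepant ones, sums of rank one modules do not suffice, already for $n=3$ [SV2]. To our knowledge, every previous existence theorem with $n\geq3$ restricts the shape of $P$.

### New results

**Theorem A.** *Let $P$ be any lattice polytope, of any dimension. There is an integer $c_0\ge1$ such that the following holds for every positive multiple $c$ of $c_0$, with $R=R_{cP}$.*

1. *$R$ has an NCCR $\Lambda=\operatorname{End}_R(W)$, where $W$ is maximal Cohen–Macaulay and has $R$ as a direct summand.*
2. *For every regular lattice triangulation $\mathcal T$ of $cP$, the crepant stacky resolution $X_{\mathcal T}\to\operatorname{Spec}R$ has a tilting object, and $D^b(\operatorname{coh}X_{\mathcal T})\simeq D^b(\operatorname{mod}\Lambda)$.*

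This is the non-commutative counterpart of the Knudsen–Mumford–Waterman theorem [KKMS], which says that $\operatorname{Spec}R_{cP}$ has a projective crepant resolution for suitable $c$. Applying that theorem to $c_0P$, we see that every Gorenstein toric singularity has a finite abelian quotient with a smooth projective crepant resolution carrying a tilting object.

**Theorem B.** *One can take $c_0=1$, and so Van den Bergh's conjecture holds for $R_P$, in each of the following cases.*

1. *$R_P$ is a local complete intersection.*
2. *$P$ is alcoved* [LP]*, that is, defined by inequalities $x_i-x_j\le c_{ij}$ with $c_{ij}\in\mathbb Z$, where $0\le i,j\le n$ and $x_0=0$.*

Part 1 is the non-commutative counterpart of the theorem of Dais, Haase and Ziegler [DHZ] on crepant resolutions of toric local complete intersections.

We do not prove the conjecture with $c=1$ for arbitrary $P$. Theorem A shows that the cone over $P$ alone is never an obstruction: any obstruction must depend on the lattice.

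### Method

On a crepant resolution, a silting object is automatically tilting. By silting reduction [AI, IY], it is then enough to find a generating sequence in which each object has no positive self-extensions *modulo the previous objects*. Successive removal of extensions was also used to construct tilting objects in [TU].

We build such a sequence by induction on $n$, fibring the resolution by curves. The key point is Proposition 5.1. Modulo objects pulled back from the base, a hyperplane cut of $P$ splits the derived category into the categories of the two halves. The cost of the cut is one category of modules over an algebra on the base, and this algebra satisfies a positivity condition. The induction closes once all positive algebras are allowed as coefficients. We then cut $P$ into simplices, which we handle by wall-crossing.

Functors are derived, and derived categories are regarded as stable $\infty$-categories. We write $D(X)$ for the quasi-coherent derived category of $X$. For an associative algebra $\mathcal A$ in $D(X)$, we write $D(X,\mathcal A)$ for its category of modules.

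## 2. Connective sequences

An object $T$ of a triangulated category is *presilting* if $\operatorname{Hom}(T,T[i])=0$ for all $i>0$. It is *silting* if, in addition, it generates the category as a thick subcategory.

Let $E_1,\dots,E_s$ be compact objects of a compactly generated category $\mathcal D$. Let $\mathcal D_j$ be the right orthogonal of all shifts of $E_1,\dots,E_j$. We call the left adjoint $\mathcal D\to\mathcal D_j$ of the inclusion the *projection*. By [Ne], it induces a fully faithful functor on the Verdier quotient $\mathcal D^c/\operatorname{thick}(E_1,\dots,E_j)$.

We call the sequence *connective* if, for each $j$, the projection of $E_j$ to $\mathcal D_{j-1}$ is presilting (possibly zero). Its *remainder* is $\mathcal D_s$. It is *full* if the remainder is zero. Two facts follow directly from the definitions.

* A connective sequence stays connective if we append compact objects whose projections form a connective sequence in its remainder.
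* A fully faithful functor that preserves colimits and compact objects commutes with the projections, and therefore preserves connective sequences.

The next lemma is a form of silting reduction [IY]. We include the proof.

**Lemma 2.1.** *Let $\mathcal C$ be a triangulated category that is linear over a commutative noetherian ring. Suppose that the modules $\operatorname{Hom}(E,F[i])$ are finitely generated and vanish for $i\gg0$, for all $E,F\in\mathcal C$. Let $T$ be presilting.*

1. *If $T\oplus E$ is presilting, then $E$ is presilting in $\mathcal C/\operatorname{thick}T$.*
2. *If $E$ is presilting in $\mathcal C/\operatorname{thick}T$, then $\operatorname{thick}(T,E)$ has a silting object with $T$ as a summand.*

*Proof.* First suppose that
$$\operatorname{Hom}(T,E[i])=0=\operatorname{Hom}(E,T[i])\qquad(i>0).\tag{2.1}$$
We claim that, for $i>0$, the group $\operatorname{Hom}(E,E[i])$ is unchanged in the quotient.

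Every $S\in\operatorname{thick}T$ fits into a triangle $S'\to S\to S''$, where $S'$ and $S''$ are built by extensions and summands from the $T[j]$ with $j\le0$ and $j\ge1$ respectively [AI]. By (2.1), every map $E\to S$ factors through $S'$, and $\operatorname{Hom}(S',E[i])=0$ for $i>0$. So any map $E\to E[i]$ that factors through $S$ is zero. This proves injectivity.

For surjectivity, consider a fraction $E\xrightarrow{u}F\leftarrow E[i]$, where the second map has cone $S\in\operatorname{thick}T$. The composite $E\to F\to S$ factors through $S'$. The map $S'\to S$ lifts to $F$, since $\operatorname{Hom}(S',E[i+1])=0$. After subtracting from $u$ a map that factors through $S'$, we can therefore lift $u$ to $E[i]$. This proves the claim, and hence part 1.

For part 2, it suffices to arrange (2.1) by taking cones with shifts of sums of copies of $T$. If $i>0$ is maximal with $\operatorname{Hom}(T,E[i])\neq0$, choose $r$ generators of this module and replace $E$ by the cone of $T^r[-i]\to E$. This lowers $i$, so finitely many steps give the first vanishing. Next, if $i>0$ is maximal with $\operatorname{Hom}(E,T[i])\ne0$, replace $E$ by the fibre of the analogous map $E\to T^r[i]$. This lowers $i$ and preserves the first vanishing. ∎

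## 3. Toric stacks

### Standard facts

We use [BCS, BH, CLS]. Let $\mathcal T$ be a lattice triangulation of $P$; it need not use all lattice points. Choose $A\subset P\cap N$ containing its vertices. Let $U\subset\mathbb A^A$ be the set of points whose vanishing coordinates are the vertices of a (possibly empty) simplex of $\mathcal T$. Put
$$X_{\mathcal T}=[U/G],\qquad G=\operatorname{Hom}(\mathbb Z^A/M,\mathbb C^*).$$
This is a smooth separated Deligne–Mumford stack with trivial canonical bundle, independent of $A$. It is proper and birational over $\operatorname{Spec}R(P,N)$. In particular, Lemma 2.1 applies to $\operatorname{Perf}X_{\mathcal T}=D^b(\operatorname{coh}X_{\mathcal T})$.

Each $h\in\mathbb Z^A$ defines a line bundle $\mathcal O(h)$. It depends only on the values of $h$ at the vertices, and it is trivial for $h\in M$. We extend these values affinely over each simplex. The character $\chi^m$ is a section of $\mathcal O(h)$ when $h+m\ge0$.

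A subcomplex $Q$ defines an open substack $X_Q$. The bundles $\mathcal O(h)$ compactly generate $D(X_Q)$, and their classes generate $K_0(\operatorname{Perf}X_Q)$. Their cohomology is graded by $M$, with
$$H^q(X_Q,\mathcal O(h))_m=\widetilde H^{q-1}(\{y\in Q: h(y)+m(y)<0\};\mathbb C).\tag{3.1}$$
Here $\widetilde H^{-1}(\emptyset)=\mathbb C$. If $C\subset A$ is not the vertex set of a simplex, then the Koszul complex on the coordinates indexed by $C$ is exact on $X_{\mathcal T}$.

### Wall-crossing

We recall the secondary polytope [GKZ, Chapter 7]. For $\omega\in\mathbb R^A$, let $\check\omega$ be the largest convex function on $P$ that is at most $\omega$ on $A$. The *regular subdivision* $S(\omega)$ has one *cell* for each maximal domain of linearity of $\check\omega$. This cell is the set of $a\in A$ in that domain with $\check\omega(a)=\omega(a)$. Refinement means containment of cells.

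Regular subdivisions, ordered by refinement, correspond to the faces of a polytope whose vertices are the regular triangulations. We call the subdivisions corresponding to edges *walls*. Any two regular triangulations refining $S$ are thus connected through walls refining $S$.

An *affine relation* is a vector $\lambda\in\mathbb Q^A$ with $\sum\lambda_a=0$ and $\sum\lambda_aa=0$. Put
$$\lambda(h)=\sum_a\lambda_ah(a),\qquad \eta(\lambda)=\tfrac12\sum_a|\lambda_a|.$$
For a wall, the relations supported on single cells span a line. We call a primitive integer vector $\lambda$ on this line the relation of the wall. We use the following case of the window theorem for variation of GIT quotients [HL, BFK]; see also [Ka].

> **Window theorem.** Let $\mathcal T_1,\mathcal T_2$ be the two triangulations refining a wall with relation $\lambda$. For each $w\in\mathbb Z$ there is an equivalence $\operatorname{Perf}X_{\mathcal T_1}\simeq\operatorname{Perf}X_{\mathcal T_2}$ that sends $\mathcal O(h)$ to $\mathcal O(h)$ whenever $w\le\lambda(h)<w+\eta(\lambda)$.

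These line bundles generate both categories. Indeed, in each $\mathcal T_i$, one of the sets $\{\lambda_a>0\}$ and $\{\lambda_a<0\}$ is not a simplex. On the terms of its Koszul complex, $\lambda$ ranges over an interval of length $\eta(\lambda)$ and attains each endpoint once. Twists of this complex therefore move any line bundle into the window.

**Lemma 3.1.** *Let $S$ be a regular subdivision and $\Theta\subset\mathbb Z^A$. Suppose that*
$$|\lambda(h-h')|<\eta(\lambda)$$
*for all $h,h'\in\Theta$ and all nonzero affine relations $\lambda$ supported on a cell of $S$. Then for any regular triangulations $\mathcal T_1,\mathcal T_2$ refining $S$, there is an equivalence $\operatorname{Perf}X_{\mathcal T_1}\simeq\operatorname{Perf}X_{\mathcal T_2}$ that sends $\mathcal O(h)$ to $\mathcal O(h)$ for all $h\in\Theta$.*

*Proof.* Connect the two triangulations through walls refining $S$. The relation $\lambda$ of each wall is supported on a cell of $S$. Hence $\lambda(\Theta)$ lies in some window $[w,w+\eta(\lambda))$. Compose the corresponding equivalences. ∎

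Taking $\Theta=\emptyset$ recovers the fact that all regular lattice triangulations of $P$ give equivalent derived categories.

### From silting objects to NCCRs

**Proposition 3.2.** *Let $R=R(P,N)$. Suppose that $\operatorname{Perf}X_{\mathcal T}$ has a silting object $T$ with $\mathcal O$ as a summand. Then $T$ is tilting, $W=\mathrm R\Gamma(T)$ is a maximal Cohen–Macaulay module with $R$ as a summand, and $\operatorname{End}(T)=\operatorname{End}_R(W)$ is an NCCR.*

*Proof.* Put $\Lambda=\mathrm R\Gamma(T^\vee\otimes T)$. Both $X_{\mathcal T}$ and $\operatorname{Spec}R$ have trivial dualizing sheaf, so Grothendieck duality [Ni] gives
$$\Lambda\cong\operatorname{RHom}_R(\Lambda,R).$$
The left side lies in degrees $\le0$, so the right side lies in degrees $\ge0$. Hence $\Lambda$ lies in degree zero, and $\operatorname{Ext}^{>0}_R(\Lambda,R)=0$. Thus $T$ is tilting and $\Lambda$ is maximal Cohen–Macaulay. The same holds for its summand $W$, which in turn has $R=\mathrm R\Gamma(\mathcal O)$ as a summand.

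The map $X_{\mathcal T}\to\operatorname{Spec}R$ is an isomorphism outside a subset of $\operatorname{Spec}R$ of codimension at least two. So $\Lambda\to\operatorname{End}_R(W)$ is an isomorphism in codimension one. Both sides are reflexive, so it is an isomorphism.

Finally, $X_{\mathcal T}$ is smooth and separated, so the category $\operatorname{Perf}X_{\mathcal T}\simeq\operatorname{Perf}\Lambda$ is homologically smooth. Hence $\Lambda$ has finite projective dimension as a bimodule, and therefore finite global dimension. ∎

**Lemma 3.3.** *The hypothesis of Proposition 3.2 is preserved if we enlarge the lattice $N$ and keep $P$ and $\mathcal T$ fixed.*

*Proof.* Let $X=X_{\mathcal T}$ and $\mathbb T=\operatorname{Hom}(M,\mathbb C^*)$. We first show that $T\oplus g^*T$ is presilting for every $g\in\mathbb T$.

Call a closed point $(g,x)\in\mathbb T\times\operatorname{Spec}R$ *good* if $T\oplus g^*T$ is presilting after localizing at $x$. Equivalently, the silting objects $T$ and $g^*T$ have the same additive closure after this localization [AI]. The complexes $\operatorname{REnd}(T\oplus g^*T)$ are the derived restrictions of a single bounded coherent complex on $\mathbb T\times\operatorname{Spec}R$. By Nakayama's lemma, the good set is open. It contains $\{1\}\times\operatorname{Spec}R$.

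Fix $(g,x)$. Since $\mathbb T$ is irreducible, there is $g_1$ such that both $(g_1,x)$ and $(g_1g^{-1},gx)$ are good. Then $T$, $g_1^*T$ and $g^*T$ all have the same additive closure at $x$. So every point is good.

The stack for the larger lattice is $[X/\Gamma]$ for a finite subgroup $\Gamma\subset\mathbb T$. Let $q:X\to[X/\Gamma]$ be the quotient map, which is finite étale. Then $q_*T$ generates and has $\mathcal O$ as a summand. It is presilting because
$$\operatorname{RHom}(q_*T,q_*T)=\bigoplus_{g\in\Gamma}\operatorname{RHom}(g^*T,T).\qquad∎$$

## 4. Positive algebras and universal sequences

Let $\operatorname{Cvx}(\mathcal T)$ be the additive monoid of convex functions $h:P\to\mathbb R\cup\{\infty\}$ such that:

* $\operatorname{dom}h=\{h<\infty\}$ is a subcomplex, possibly empty;
* $h$ is affine on the simplices of $\operatorname{dom}h$ and integral at their vertices.

For such $h$, let $\mathcal O(h)$ be the pushforward to $X_{\mathcal T}$ of the corresponding line bundle on $X_{\operatorname{dom}h}$. A convex subcomplex contains every simplex whose vertices it contains, so $X_{\operatorname{dom}h}$ is the complement of a divisor. We have
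$$\mathcal O(h)\otimes\mathcal O(h')=\mathcal O(h+h').$$
For a convex subcomplex $Q$, let $\iota_Q$ be the function that is $0$ on $Q$ and $\infty$ elsewhere.

For a submonoid $H\subset\operatorname{Cvx}(\mathcal T)$, let $\operatorname{Pos}(H)\subset D(X_{\mathcal T})$ be the smallest full subcategory that contains $\mathcal O(h)$ for all $h\in H$ and is closed under colimits and extensions. It contains $\mathcal O$, and it is closed under cones and tensor products. Negative shifts are not allowed.

**Definition 4.1.** A sequence $E_1=\mathcal O,E_2,\dots,E_s$ in $\operatorname{Perf}X_{\mathcal T}$ is *$H$-universal* if the following holds. For every associative algebra $\mathcal A$ whose underlying object lies in $\operatorname{Pos}(H)$, the free modules $\mathcal A\otimes E_j$ form a full connective sequence in $D(X_{\mathcal T},\mathcal A)$.

**Lemma 4.2.** *Suppose that an $H$-universal sequence exists. Let $Q$ be an $n$-dimensional convex subcomplex with $\iota_Q\in H$, for example $Q=P$. Then $\operatorname{Perf}X_Q$ has a silting object with $\mathcal O$ as a summand.*

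*Proof.* Take $\mathcal A=\mathcal O(\iota_Q)$, whose category of modules is $D(X_Q)$. Apply Lemma 2.1(2) repeatedly. ∎

### Projection along a lattice direction

Suppose now that $N=N'\times\mathbb Z$, and write $\pi(x,z)=x$. Let $M'$ be the group of integral affine functions for $N'$, so that $M=M'\oplus\mathbb Zz$.

Let $\mathcal B$ be a lattice triangulation of $\pi(P)$. We say that $\mathcal T$ *lies over* $\mathcal B$ if $\pi$ maps each simplex of $\mathcal T$ onto a simplex of $\mathcal B$. In that case images and preimages of subcomplexes are subcomplexes. There is also a morphism $\pi:X_{\mathcal T}\to X_{\mathcal B}$. It pulls back the coordinate of a vertex $v$ to the product of the coordinates of the vertices above $v$, and $\pi^*\mathcal O(b)=\mathcal O(b\circ\pi)$.

**Lemma 4.3.** *For $h\in\operatorname{Cvx}(\mathcal T)$ and $k\in\mathbb Z$, put*
$$h_k(x)=\min_{z:\,(x,z)\in P}\,(h(x,z)+kz).$$
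*Then $h_k\in\operatorname{Cvx}(\mathcal B)$, and $\pi_*\mathcal O(h)\cong\bigoplus_{k\in\mathbb Z}\mathcal O(h_k)$.*

*Proof.* Let $Q=\operatorname{dom}h$. The function $h_k$ is convex, with domain $\pi(Q)$. Over a vertex of $\pi(Q)$ the minimum is attained at a vertex of $\mathcal T$, so it is an integer.

Let $\tau$ be a simplex of $\pi(Q)$. Write a point $y\in Q$ above $\tau$ in barycentric coordinates as $y=\sum c_aa$, where the vertices $a$ lie above vertices of $\tau$. Then
$$(h+kz)(y)\ge\sum c_ah_k(\pi a).$$
So on $\tau$ the function $h_k$ is at least the affine interpolation of its values at the vertices. Convexity gives the reverse inequality. Thus $h_k\in\operatorname{Cvx}(\mathcal B)$.

It suffices to prove the formula for the morphism $X_Q\to X_{\pi Q}$. The characters $\chi^{kz}$ give a map $\bigoplus\mathcal O(h_k)\to\pi_*\mathcal O(h)$. We test it on each chart $X_\tau$ by twisting with an arbitrary $\mathcal O(b)$ and taking cohomology. For $m\in M'$, the set
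$$\{y\in Q\cap\pi^{-1}\tau : (h+kz+(b+m)\circ\pi)(y)<0\}$$
is convex, since $b$ is affine on $\tau$. It is empty exactly when $h_k+b+m\ge0$ on $\tau$. By (3.1), the cohomology of weight $m+kz$ on both sides is $\mathbb C\chi^{m+kz}$ in degree zero in that case, and zero otherwise. ∎

## 5. Cutting

A *cutting* of $P$ is a finite rooted binary tree of $n$-dimensional polytopes, called *pieces*. The root is $P$. Each piece $Q$ that is not a leaf has two children
$$Q_\pm=Q\cap\{\pm m_Q\ge0\},$$
where $m_Q$ is an affine function. The leaves need not meet face to face.

Suppose that $\mathcal T$ lies over $\mathcal B$. We call a cutting *adapted* if every piece is a subcomplex of $\mathcal T$ and every $m_Q$ has the form $z-\ell$ with $\ell\in M'$. Write $m_Q^+=\max(m_Q,0)$. For any piece $Q$, define the Verdier quotient
$$\operatorname{Rel}(Q)=\operatorname{Perf}X_Q\big/\operatorname{thick}(\pi^*\operatorname{Perf}X_{\mathcal B}).$$

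**Proposition 5.1.** *Fix an adapted cutting and submonoids $H\subset\widetilde H\subset\operatorname{Cvx}(\mathcal T)$ and $H'\subset\operatorname{Cvx}(\mathcal B)$. Assume the following.*

* **(a)** *$X_{\mathcal B}$ has an $H'$-universal sequence $E_\bullet$.*
* **(b)** *$\widetilde H$ contains $\iota_Q$ and $\iota_Q+m_Q^+$ for every non-leaf $Q$. Moreover $h_k\in H'$ for all $h\in\widetilde H$ and $k\in\mathbb Z$.*
* **(c)** *Every leaf $Q$ satisfies one of two conditions:*
  * **(i)** *$\operatorname{Rel}(Q)=0$;*
  * **(ii)** *$\operatorname{Rel}(Q)$ has a silting object, and $\mathcal O(h)|_{X_Q}$ is a colimit of copies of $\mathcal O$ for every $h\in H$.*

*Then $X_{\mathcal T}$ has an $H$-universal sequence.*

*Proof.* Write $X=X_{\mathcal T}$ and $B=X_{\mathcal B}$. Fix an algebra $\mathcal A\in\operatorname{Pos}(H)$. The perfect complexes we construct will not depend on $\mathcal A$. Since $\pi_*$ preserves colimits and extensions, (b) and Lemma 4.3 give
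$$\pi_*(\mathcal A\otimes\mathcal O(h))\in\operatorname{Pos}(H')\qquad(h\in\widetilde H).\tag{5.1}$$
For a piece $Q$, put
$$\mathcal K(Q)=\{F\in D(X_Q,\mathcal A):\pi_*F=0\},$$
and let $\kappa_Q:D(X_Q,\mathcal A)\to\mathcal K(Q)$ be the projection.

**Step 1: importing the sequence from the base.** Let $\mathcal D$ be a compactly generated module category over $D(B)$. Let $Y\in\mathcal D$ be an object such that $E\mapsto Y\otimes E$ has a colimit-preserving right adjoint $\rho$. Then $\mathcal E=\rho(Y)$ is the internal endomorphism algebra of $Y$, and relative tensor product with $Y$ gives a functor $D(B,\mathcal E)\to\mathcal D$ [Lu, §§4.7.1, 4.8.4]. This functor sends $\mathcal E\otimes E$ to $Y\otimes E$, and it preserves colimits and compact objects.

Since $D(B)$ is generated by dualizable objects, $\rho$ satisfies the projection formula. The functor is therefore fully faithful on free modules, and hence fully faithful. By (a), we conclude:

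> $(*)$ If $\rho(Y)\in\operatorname{Pos}(H')$, then $Y\otimes E_\bullet$ is a connective sequence in $\mathcal D$ with remainder $\ker\rho$.

Apply $(*)$ with $\mathcal D=D(X,\mathcal A)$, $Y=\mathcal A$ and $\rho=\pi_*$. By (5.1), the sequence $\mathcal A\otimes\pi^*E_\bullet$ is connective, with remainder $\mathcal K(P)$. Our sequence begins with $\pi^*E_\bullet$.

**Step 2: the algebra of a cut is positive.** Let $Q$ be a non-leaf, and let $L=\mathcal O(m_Q^+)$ on $X_Q$. The sections $\chi^{-m_Q}$ and $\chi^0$ of $L$ have non-vanishing loci $X_{Q_+}$ and $X_{Q_-}$. These cover $X_Q$, so we have an exact sequence
$$0\to L^{-1}\to\mathcal O^{\oplus2}\to L\to0.\tag{5.2}$$
Put $\mathcal A_j=\pi_*(\mathcal A|_{X_Q}\otimes L^j)$. By (5.1), both $\mathcal A_0$ and $\mathcal A_1$ lie in $\operatorname{Pos}(H')$. By (5.2), so does
$$\mathcal A_{-1}[1]=\operatorname{cone}(\mathcal A_0^{\oplus2}\to\mathcal A_1).$$

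Take $\mathcal D=\mathcal K(Q)$ and $Y=\kappa_Q(\mathcal A\otimes L)$, so that $\rho(F)=\pi_*(F\otimes L^{-1})$. The bar construction for the adjunction $(\mathcal A\otimes\pi^*(-),\pi_*)$ gives an augmented simplicial object $Z_\bullet\to\mathcal A\otimes L$, with
$$Z_p=\mathcal A\otimes\pi^*(\mathcal A_0^{\otimes p}\otimes\mathcal A_1).$$
Its realization $|Z_\bullet|$ is left orthogonal to $\mathcal K(Q)$. After applying $\pi_*$ there is an extra degeneracy, so the augmentation becomes an equivalence. Hence
$$Y=\operatorname{cone}(|Z_\bullet|\to\mathcal A\otimes L).$$
Applying $\pi_*(-\otimes L^{-1})$ and the projection formula gives a triangle
$$\mathcal A_0\longrightarrow\rho(Y)\longrightarrow\big|\,\mathcal A_{-1}[1]\otimes\mathcal A_0^{\otimes\bullet}\otimes\mathcal A_1\,\big|.$$
Both outer terms lie in $\operatorname{Pos}(H')$, so $\rho(Y)$ does too. By $(*)$, the sequence
$$Y\otimes\pi^*E_\bullet=\kappa_Q(\mathcal A\otimes L\otimes\pi^*E_\bullet)$$
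is connective in $\mathcal K(Q)$. Its remainder is
$$\mathcal K'=\{F\in D(X_Q,\mathcal A):\pi_*F=\pi_*(F\otimes L^{-1})=0\}.$$

**Step 3: the remainder splits.** We claim that restriction is an equivalence
$$\mathcal K'\simeq\mathcal K(Q_+)\times\mathcal K(Q_-).\tag{5.3}$$
Let $Q_0=Q_+\cap Q_-$. It lies in a graph over the base, so its vertices have distinct images under $\pi$. Hence every $\mathcal O(h)$ on $X_{Q_0}$ is pulled back from $B$. These bundles generate, so $\pi_*$ kills no nonzero object of $D(X_{Q_0})$.

Let $F\in\mathcal K'$. By (5.2), $\pi_*(F\otimes L^j)=0$ for all $j\ge0$. Take colimits along each of the two sections of $L$, and along their product. This shows that $\pi_*$ kills the restrictions of $F$ to $X_{Q_+}$, $X_{Q_-}$ and $X_{Q_0}$. In particular, $F|_{X_{Q_0}}=0$.

Conversely, let $F_\pm\in\mathcal K(Q_\pm)$. Inside $X_{Q_\pm}$, the open substack $X_{Q_0}$ is the non-vanishing locus of the function $\chi^{\pm m_Q}$. So $\pi_*(F_\pm|_{X_{Q_0}})=0$, and $F_\pm$ vanishes on $X_{Q_0}$. Thus $F_+$ and $F_-$ glue uniquely. Since $L$ is trivial on both open sets, Mayer–Vietoris shows that the glued object lies in $\mathcal K'$. Zariski descent now gives (5.3). It also identifies the projection to $\mathcal K'$ with restriction followed by $(\kappa_{Q_+},\kappa_{Q_-})$.

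**Step 4: performing all the cuts.** Let $h$ be an integer function on the vertices of a piece $Q$. Extend it to a function $\tilde h$ on all vertices $(v,z)$ of $\mathcal T$ as follows. If $v\notin\pi(Q)$, use the value $0$. Otherwise use the value of $h$ at the nearest point of the segment $Q\cap\pi^{-1}(v)$; that point is a vertex.

Let $Q'$ be a piece whose interior is disjoint from that of $Q$. Then $Q$ and $Q'$ lie on opposite sides of a graph $z=\ell(x)$. So $\tilde h$ is constant on the vertices in each fibre of $Q'$. Therefore:

> $(**)$ The bundle $\mathcal O(\tilde h)$ extends $\mathcal O(h)$ to $X$, and its restriction to every such $X_{Q'}$ is pulled back from $B$.

Now perform the cuts one at a time, parents before children. When cutting $Q$, append the objects $\tilde L\otimes\pi^*E_\bullet$, where $\tilde L$ extends $L$ as in $(**)$.

We claim that at each stage the sequence tensored with $\mathcal A$ is connective, with remainder $\prod\mathcal K(Q')$ over the current pieces $Q'$. Indeed, by $(**)$ the new objects project to zero in every factor except $\mathcal K(Q)$, and Steps 2 and 3 apply in that factor. At the end, the remainder is $\prod_{Q\text{ a leaf}}\mathcal K(Q)$.

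**Step 5: the leaves.** For a leaf of type (i), pullbacks generate $D(X_Q)$, so $\mathcal K(Q)=0$. Let $Q$ be a leaf of type (ii). We write $\mathcal K^{\mathcal O}$ and $\kappa^{\mathcal O}$ for the constructions above in the case $\mathcal A=\mathcal O$.

We first extend a silting object of $\operatorname{Rel}(Q)$ to $X$. The essential image of $\operatorname{Perf}X$ in $\prod\mathcal K^{\mathcal O}(Q')$ is a full triangulated subcategory, since it is the image of a Verdier quotient under a fully faithful functor. Consider those $F\in\operatorname{Perf}X_Q$ for which $(0,\dots,\kappa_Q^{\mathcal O}F,\dots,0)$ lies in this image. They form a strictly full triangulated subcategory, which contains every $\mathcal O(h)$ by $(**)$. It is therefore dense, and its Grothendieck group surjects onto $K_0(\operatorname{Perf}X_Q)$. By Thomason's classification of dense subcategories [Th], it is all of $\operatorname{Perf}X_Q$.

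So there is $F_Q\in\operatorname{Perf}X$ that is silting in $\operatorname{Rel}(Q)$ and zero in $\operatorname{Rel}(Q')$ for all other leaves $Q'$.

By (ii), $\mathcal A|_{X_Q}$ is built from $\mathcal O$ by colimits and extensions. Hence $\pi_*(\mathcal A\otimes\kappa^{\mathcal O}_QF_Q)=0$. Also, $\mathcal A\otimes-$ takes objects built from pullbacks to objects left orthogonal to $\mathcal K(Q)$. It follows that
$$\kappa_Q(\mathcal A\otimes F_Q)=\mathcal A\otimes\kappa_Q^{\mathcal O}F_Q.$$
The endomorphism complex of this module is
$$\operatorname{RHom}_{X_Q}(F_Q,\mathcal A\otimes\kappa_Q^{\mathcal O}F_Q).$$
As a functor of the underlying object of $\mathcal A$, this expression preserves colimits and extensions. For $\mathcal A=\mathcal O$ it lies in degrees $\le0$. So it always lies in degrees $\le0$.

Finally, $F_Q$ and the pullbacks generate $\operatorname{Perf}X_Q$, so this module generates $\mathcal K(Q)$. Appending the objects $F_Q$ therefore gives a full connective sequence for every $\mathcal A$. ∎

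## 6. Simplices

A leaf that is a simplex carries a fine triangulation, imposed on it by the rest of the construction. We show that wall-crossing removes this triangulation while keeping track of the pullbacks from the base.

**Proposition 6.1.** *Let $Q$ be a lattice $n$-simplex with no facet parallel to the $z$-axis. Let $\mathcal T$ be a regular lattice triangulation of $Q$ lying over a regular lattice triangulation $\mathcal B$ of $\pi(Q)$. Then*
$$\operatorname{Rel}(\mathcal T,\mathcal B):=\operatorname{Perf}X_{\mathcal T}\big/\operatorname{thick}(\pi^*\operatorname{Perf}X_{\mathcal B})$$
*has a silting object.*

*Proof.* **Step 1: a minimal pair.** Write the unit vector in the $z$-direction as $\sum c_uu$, where $u$ runs over the vertices of $Q$ and $\sum c_u=0$. No $c_u$ vanishes, by the assumption on facets. Put
$$C_\pm=\{u:\pm c_u>0\},\qquad p_\pm=\frac{\sum_{u\in C_\pm}|c_u|\,u}{\sum_{u\in C_\pm}|c_u|}.$$
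Then $p_+$ lies directly above $p_-$. The upper facets of $Q$ are those omitting a vertex of $C_-$, and the lower facets are those omitting a vertex of $C_+$.

Let $\mathcal T_0$ be the regular triangulation obtained by stellar subdivision at $p_+$ and $p_-$. Its maximal simplices have vertex sets
$$\{p_+,p_-\}\cup(C_+\setminus u)\cup(C_-\setminus u'),\qquad u\in C_+,\ u'\in C_-.$$
Each has the vertical edge $[p_-,p_+]$. Its facet opposite $p_-$ lies in the upper facet of $Q$ omitting $u'$. Its facet opposite $p_+$ lies in the lower facet of $Q$ omitting $u$.

Consequently $\mathcal T_0$ lies over a triangulation $\mathcal B_0$, namely the common refinement of the projections of the upper and lower boundaries of $Q$. If we write $Q=\{g_-(x)\le z\le g_+(x)\}$, then the maximal simplices of $\mathcal B_0$ are the domains of linearity of the convex function $g_--g_+$.

The facets of $Q$ are subcomplexes of $\mathcal T$, so $\mathcal B$ subdivides $\mathcal B_0$. Let $A$ and $A'$ be the vertex sets of $\mathcal T$ and $\mathcal B$. The set $A$ contains both endpoints of the fibre above each point of $A'$. In particular, it contains the vertices of $\mathcal T_0$.

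**Step 2: reduction to the minimal pair.** Let $S_0=S((g_--g_+)|_{A'})$. Both $\mathcal B$ and $\mathcal B_0$ refine $S_0$.

Let $S=S(\omega)$ be any regular subdivision of $A'$ refining $S_0$, and let $C$ be a cell of $S$. Since $g_\pm$ are affine on $\operatorname{conv}C$, we have
$$\operatorname{conv}(A\cap\pi^{-1}C)=Q\cap\pi^{-1}(\operatorname{conv}C).$$
It follows that $\pi^*S:=S(\omega\circ\pi)$ is a regular subdivision of $A$ with cells $A\cap\pi^{-1}C$.

Call a pair of regular triangulations $(\mathcal T_1,\mathcal B_1)$ *admissible* if $\mathcal B_1$ refines $S_0$ and $\mathcal T_1$ refines $\pi^*\mathcal B_1$. In that case $\mathcal T_1$ lies over $\mathcal B_1$. Every regular triangulation refining $S_0$ belongs to an admissible pair. Both $(\mathcal T,\mathcal B)$ and $(\mathcal T_0,\mathcal B_0)$ are admissible.

We claim that any two admissible pairs $(\mathcal T_i,\mathcal B_i)$, $i=1,2$, have equivalent categories $\operatorname{Rel}$. It suffices to treat two cases.

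* $\mathcal B_1=\mathcal B_2$. Put $S=\mathcal B_1$, $\mu=0$ and $\Theta'=\mathbb Z^{A'}$.
* $\mathcal B_1$ and $\mathcal B_2$ are joined by a wall $S$ refining $S_0$, with relation $\mu$. Put $\Theta'=\{b\in\mathbb Z^{A'}:0\le\mu(b)<\eta(\mu)\}$.

In both cases the bundles $\mathcal O(b)$ with $b\in\Theta'$ generate each $\operatorname{Perf}X_{\mathcal B_i}$.

Let $\lambda\neq0$ be a relation supported on a cell of $\pi^*S$. Summing its coefficients along the fibres of $\pi$ gives a relation $\pi_*\lambda$ supported on a cell of $S$. This is a multiple of $\mu$, and $\eta(\pi_*\lambda)\le\eta(\lambda)$ by the triangle inequality. For $b,b'\in\Theta'$, the number
$$|\lambda(b\circ\pi-b'\circ\pi)|=|(\pi_*\lambda)(b-b')|$$
is zero if $\pi_*\lambda=0$, and is less than $\eta(\pi_*\lambda)$ otherwise. In either case it is less than $\eta(\lambda)$.

Apply Lemma 3.1 to $\pi^*S$ and $\Theta=\Theta'\circ\pi$. It gives an equivalence $\operatorname{Perf}X_{\mathcal T_1}\simeq\operatorname{Perf}X_{\mathcal T_2}$ that matches the subcategories generated by pullbacks. This proves the claim.

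**Step 3: the minimal pair.** We now use only the vertices of $\mathcal T_0$ and $\mathcal B_0$. For each sign $\epsilon$ with $|C_\epsilon|\ge2$, let $\lambda_\epsilon$ be the primitive relation on $C_\epsilon\cup\{p_\epsilon\}$ that is positive on $C_\epsilon$. These relations have disjoint supports and span all affine relations. Put
$$\Theta'=\{b:0\le\lambda_\epsilon(b\circ\pi)<\eta(\lambda_\epsilon)\text{ for each such }\epsilon\}.$$
For each such $\epsilon$, the set $\pi(C_\epsilon)$ is not a simplex of $\mathcal B_0$. The only vertices identified by $\pi$ are $p_+$ and $p_-$. So the Koszul complex on $\pi(C_\epsilon)$ changes $b\circ\pi$ only on $C_\epsilon$. It moves $\lambda_\epsilon(b\circ\pi)$ into its window without affecting the other relation. Hence the bundles $\mathcal O(b)$ with $b\in\Theta'$ generate $\operatorname{Perf}X_{\mathcal B_0}$.

For $\lambda=\sum s_\epsilon\lambda_\epsilon\ne0$ and $b,b'\in\Theta'$, we have
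$$|\lambda(b\circ\pi-b'\circ\pi)|<\sum|s_\epsilon|\,\eta(\lambda_\epsilon)=\eta(\lambda).$$
Apply Lemma 3.1 to the subdivision with a single cell, and pass from $\mathcal T_0$ to the trivial triangulation of $Q$. This identifies $\operatorname{Rel}(\mathcal T_0,\mathcal B_0)$ with the quotient of $\operatorname{Perf}[\mathbb A^{n+1}/G]$ by a subcategory generated by bundles $\mathcal O(h)$, where $G$ is now a finite abelian group.

On this stack there are finitely many such bundles up to isomorphism, one for each character of $G$, and their sum is tilting. By Lemma 2.1(1), the quotient has a silting object. ∎

## 7. Proof of Theorem A

We need a rational version of a theorem of Tverberg [Tv].

**Lemma 7.1.** *Every rational polytope has a cutting by rational hyperplanes whose leaves are simplices.*

*Proof.* We use induction on the dimension $n$; the case $n\le1$ is trivial. Choose a vertex $v$. The polytope is the union of the pyramids with apex $v$ over the facets not containing $v$. Cut successively along all facet hyperplanes of these pyramids that pass through $v$. Each resulting piece is the intersection of one pyramid with a cone with apex $v$. It is therefore a pyramid over a rational $(n-1)$-polytope. Cut its base by induction, and join each cut to $v$. ∎

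Let $\Sigma$ be a finite set of rational affine hyperplanes. The signs $(+,0,-)$ of their equations partition $P$ into *strata*. We call $\mathcal T$ *compatible* with $\Sigma$ if each simplex lies weakly on one side of each hyperplane. In that case, let $H(\Sigma)\subset\operatorname{Cvx}(\mathcal T)$ be the submonoid of functions that, on each stratum, are either identically $\infty$ or the restriction of an element of $M$.

**Theorem 7.2.** *Let $P\subset\mathbb R^n$ be an $n$-dimensional rational polytope, $N_0\subset\mathbb Q^n$ a lattice, and $\Sigma$ a finite set of rational hyperplanes. Then there are a lattice $N\supset N_0$ and a regular $N$-lattice triangulation $\mathcal T$ of $P$, compatible with $\Sigma$, such that $X_{\mathcal T}$ has an $H(\Sigma)$-universal sequence.*

*Proof.* We use induction on $n$. For $n=0$ we have $X_{\mathcal T}=\mathbb A^1$. Every object of $\operatorname{Pos}(H(\Sigma))$ lies in degrees $\le0$, so the one-term sequence $\mathcal O$ is universal. Now let $n\ge1$.

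**The cutting.** Cut $P$ along $\Sigma$, and then cut each resulting piece into simplices by Lemma 7.1. Let $\widetilde\Sigma$ consist of $\Sigma$, all hyperplanes used in the cutting, and the facet hyperplanes of $P$. Choose rational linear coordinates $(x,z)$ so that the $z$-axis is parallel to no member of $\widetilde\Sigma$. The members of $\widetilde\Sigma$ are then graphs $z=\ell_i(x)$.

**The lattice.** Let $\Sigma'$ be the set of hyperplanes of the form $\{\ell_i=\ell_j\}$ in $\mathbb R^{n-1}$. Apply the induction hypothesis to $(\pi(P),\pi(N_0),\Sigma')$, obtaining $N'$ and $\mathcal B$.

Now multiply the coordinate $z$, and with it each $\ell_i$, by a sufficiently divisible positive integer. This does not change $\Sigma'$. We may then assume that $z$ is integral on $N_0$ and that every $\ell_i$ lies in $M'$. Put $N=N'\times\mathbb Z\supset N_0$.

**The triangulation.** Let $\psi$ be a convex function whose domains of linearity are the maximal simplices $\tau$ of $\mathcal B$. On each $\tau$ the functions $\ell_i$ are totally ordered, since $\mathcal B$ is compatible with $\Sigma'$. So the domains of linearity of the convex function
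$$\psi(x)+\sum_i|z-\ell_i(x)|$$
on $P$ have the form $\{x\in\tau,\ \ell_i(x)\le z\le\ell_j(x)\}$. Their vertices are lattice points above vertices of $\mathcal B$. Refine this subdivision, without adding vertices, to a regular triangulation $\mathcal T$. Then $\mathcal T$ lies over $\mathcal B$ and is compatible with $\widetilde\Sigma$, and the cutting is adapted.

We apply Proposition 5.1 with
$$H=H(\Sigma),\qquad\widetilde H=H(\widetilde\Sigma),\qquad H'=H(\Sigma').$$
Condition (a) is the induction hypothesis.

**Condition (b).** The pieces are unions of strata of $\widetilde\Sigma$, so $\iota_Q$ and $\iota_Q+m_Q^+$ lie in $\widetilde H$.

Let $h\in\widetilde H$, and let $\sigma$ be a stratum of $\Sigma'$. The order of the $\ell_i$ is constant on $\sigma$. So the part of $P$ above $\sigma$ is a stack of graphs $z=\ell_i(x)$ and open bands between them, and each graph or band lies in one stratum of $\widetilde\Sigma$. On each band, $h+kz$ is either infinite or has constant slope in the $z$-direction.

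Hence either $h_k=\infty$ on $\sigma$, or the minimum defining $h_k$ is attained along one fixed graph. In the second case
$$h_k(x)=m(x,\ell_i(x))+k\ell_i(x)\qquad(x\in\sigma)$$
for some $m\in M$ and some $i$. The right side belongs to $M'$. Together with Lemma 4.3, this gives $h_k\in H'$.

**Condition (c).** A leaf $Q$ is a lattice simplex whose facet hyperplanes belong to $\widetilde\Sigma$. The restrictions of $\mathcal T$ to $Q$ and of $\mathcal B$ to $\pi(Q)$ are regular. So $\operatorname{Rel}(Q)$ has a silting object by Proposition 6.1.

Let $h\in H(\Sigma)$. The leaf $Q$ lies weakly on one side of each member of $\Sigma$, so the relative interior of each face of $Q$ lies in one stratum. Thus $F=Q\cap\operatorname{dom}h$ is a closed convex union of faces of $Q$. It is therefore a single face, possibly empty, and $h|_F$ is the restriction of an element of $M$.

Choose $u\in M$ that is nonnegative on $Q$ and vanishes on $Q$ exactly along $F$. Then $\mathcal O(h)|_{X_Q}\cong\mathcal O[\chi^{-u}]$, which is a colimit of copies of $\mathcal O$. So every leaf is of type (ii), and Proposition 5.1 applies. ∎

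*Proof of Theorem A.* Apply Theorem 7.2 with $N_0=\mathbb Z^n$ and $\Sigma=\emptyset$. By Lemma 4.2, $X_{\mathcal T}$ has a silting object with $\mathcal O$ as a summand.

Choose $c_0$ with $N\subset\frac1{c_0}\mathbb Z^n$. For each multiple $c$ of $c_0$, Lemma 3.3 gives such a silting object for the lattice $\frac1c\mathbb Z^n$. Proposition 3.2 gives part 1, and it gives part 2 for the triangulation $c\mathcal T$. Lemma 3.1 with $\Theta=\emptyset$ extends part 2 to every regular lattice triangulation of $cP$. ∎

## 8. Proof of Theorem B

Call a piece $Q$ *thin* if the vertices of $\mathcal T$ in $Q$ have distinct images under $\pi$, except for at most one pair of the form $(v,j),(v,j+1)$. On a thin piece, every integer function on the vertices has the form $b\circ\pi+kz$. So every $\mathcal O(h)$ is a pullback, and $\operatorname{Rel}(Q)=0$.

Proposition 5.1 and Lemma 4.3 therefore give the following statement, which needs no change of lattice.

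**Corollary 8.1.** *Suppose that $\mathcal T$ lies over $\mathcal B$ and that $P$ has an adapted cutting with thin leaves. If $X_{\mathcal B}$ has a $\operatorname{Cvx}(\mathcal B)$-universal sequence, then $X_{\mathcal T}$ has a $\operatorname{Cvx}(\mathcal T)$-universal sequence.*

In both cases of Theorem B, we will find a regular lattice triangulation of $P$ whose stack has a silting object with $\mathcal O$ as a summand. The last paragraph of Section 7 then applies with $c_0=1$.

### Alcoved polytopes

The hyperplanes $x_i-x_j\in\mathbb Z$ define a regular unimodular triangulation $\mathcal T_n$ of the cube $[-r,r]^n$. With $z=x_n$, it lies over $\mathcal T_{n-1}$.

Cut the cube along all hyperplanes $z-x_i\in\mathbb Z$ with $0\le i<n$. This cutting is adapted, and each leaf lies in a parallelepiped
$$\{k_i\le z-x_i\le k_i+1\ \text{ for }0\le i<n\}.$$
Moving one step in the $z$-direction increases each of the $n$ coordinates $z-x_i$ by one. So the only two lattice points of the parallelepiped in a common fibre are its bottom and top corners. Thus the leaves are thin.

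By induction and Corollary 8.1, $X_{\mathcal T_n}$ has a $\operatorname{Cvx}(\mathcal T_n)$-universal sequence. For large $r$, any given alcoved polytope is a convex subcomplex of $\mathcal T_n$. Lemma 4.2 now proves Theorem B(2).

### Local complete intersections

Let $P'$ be a lattice polytope, and let $0\ne\ell\in M'$ be nonnegative on $P'$. Put
$$P'[\ell]=\{(x,z):x\in P',\ 0\le z\le\ell(x)\}.$$
Nakajima's theorem ([Na]; see [DHZ, §4]) says that $R_P$ is a local complete intersection exactly when, up to lattice equivalence, $P$ is obtained from a point by iterating $P'\mapsto P'[\ell]$.

Let $\mathcal B$ be a regular unimodular triangulation of $P'$. For a vertex $v$, let $t_v$ be the piecewise affine function that is $1$ at $v$ and $0$ at the other vertices. Its support is the closed star $\operatorname{St}(v)$. A *tile at $v$* is a convex polytope of the form
$$K_v=\{(x,z):x\in\operatorname{St}(v),\ a_v(x)\le z\le a_v(x)+t_v(x)\},$$
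where $a_v$ is affine on simplices and integral at vertices. The *shear* by $m\in M'$ is the map $(x,z)\mapsto(x,z+m(x))$.

We say that $\mathcal B$ *has tiles* if one can choose a tile $K_v$ at each vertex with the following property: every $P'[\ell]$ has a cutting along graphs of elements of $M'$ whose leaves are shears of the $K_v$. The triangulation of a point has tiles, with $K_v=[0,1]$.

Theorem B(1) follows by induction from the next lemma, Corollary 8.1 and Lemma 4.2.

**Lemma 8.2.** *Suppose that $\mathcal B$ has tiles, and let $P=P'[\ell]$. Then $P$ has a regular unimodular triangulation $\mathcal T$ that lies over $\mathcal B$, admits an adapted cutting with thin leaves, and has tiles.*

*Proof.* **The triangulation.** Fix a cutting of $P$ into shears of the $K_v$. Order the leaves from bottom to top, by listing the lower child before the upper child at every cut. Suppose that the $i$-th leaf is a tile at $v_i$, and put $\phi_i=t_{v_1}+\dots+t_{v_i}$. Then the $i$-th leaf is
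$$\{x\in\operatorname{St}(v_i),\ \phi_{i-1}(x)\le z\le\phi_i(x)\}.$$
Its part above each maximal simplex containing $v_i$ is a unimodular simplex.

Let $\psi$ be a convex function inducing $\mathcal B$. For $C\gg0$, the function $C\psi(x)+\sum_i|z-\phi_i(x)|$ is convex, and these simplices are its domains of linearity. So they form a regular unimodular triangulation $\mathcal T$ lying over $\mathcal B$. The cutting is adapted, and its leaves are thin.

**The new tiles.** Fix a vertex $v$ of $\mathcal B$, and let $d=\ell(v)$. The vertices of $\mathcal T$ above $v$ are $(v,0),\dots,(v,d)$. Exactly $d$ leaves are tiles at $v$. From bottom to top, let them be the shears of $K_v$ by $m_1,\dots,m_d$.

On $P\cap\pi^{-1}\operatorname{St}(v)$, define
$$s_j=z-m_j,\qquad c_j=\min(\max(s_j,a_v),\,a_v+t_v)\qquad(1\le j\le d),$$
and put $c_0=a_v+t_v$ and $c_{d+1}=a_v$. The top and bottom of each leaf lie in graphs of the $\phi_i$, so each $c_j$ is affine on the simplices of $\mathcal T$. Comparing values at vertices gives
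$$c_j-c_{j+1}=t_{(v,j)}\qquad(0\le j\le d).\tag{8.1}$$

Let $w$ be a new coordinate, and consider the convex polytope
$$\widehat K_v=\{(x,z,w):(x,z)\in P,\ (x,w)\in K_v\}.$$
Cut it along $w=s_1$, cut the lower part along $w=s_2$, and continue up to $w=s_d$. Call the resulting polytopes $K_{(v,0)},\dots,K_{(v,d)}$, from top to bottom.

The fibres of $K_{(v,j)}$ that have positive length are exactly the nondegenerate intervals $[c_{j+1},c_j]$. A full-dimensional convex polytope is the closure of the union of its fibres of positive length. So by (8.1), $K_{(v,j)}$ is a tile at $(v,j)$.

We also note that every $K_{(v,i)}$ lies on one side of every hyperplane $w=s_j$. For $i\ge j$, we have $w\le s_j$ by construction. For $i<j$, on a fibre of positive length we have $c_j\le c_{i+1}<c_0$, and hence $s_j\le c_j\le w$.

**Cutting into the new tiles.** Let $0\ne u\in M$ be nonnegative on $P$. We must cut $P[u]$ into shears of the tiles $K_{(v,j)}$.

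Write $u=m+kz$ with $m\in M'$. If $k\ge0$, then $m\geq0$ on $P'$. If $k<0$, then $u=(m+k\ell)+|k|(\ell-z)$, and $m+k\ell\ge0$ on $P'$. Moreover, the cut $w=u_1$ divides $P[u_1+u_2]$ into $P[u_1]$ and a shear of $P[u_2]$. So it suffices to treat the three cases $u\in M'$, $u=z$ and $u=\ell-z$.

If $u\in M'$, pull back a cutting of $P'[u]$ into tiles. This cuts $P[u]$ into shears of the $\widehat K_v$, which we cut further as above.

Now do this for $u=\ell$, starting from the same cutting that defined $\mathcal T$. The shear by $m_j$ takes the hyperplane $w=s_j$ to the hyperplane $w=z$. So every resulting tile lies on one side of $w=z$. Restrict this cutting of $P[\ell]$ to each side of $w=z$, omitting the cuts that become trivial. The lower side is $P[z]$, and the upper side is a shear of $P[\ell-z]$. Both are therefore cut into shears of tiles. ∎
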